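\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Hyp}{\mathbf{H}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}

\title{Simple curves on handlebodies and\\ two-generator Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Robert Riley conjectured that a Kleinian group generated by two non-commuting parabolic elements is a free group, a two-bridge link group, or one of the related orbifold groups known as Heckoid groups. In the last two cases the failure of freeness has a topological cause: a \emph{simple} closed curve on the boundary of the handlebody determined by the generators has acquired finite order. We prove that this is so for every pair of M\"obius transformations which generates a Kleinian group and does not generate it freely, with no restriction on the generators or on torsion (see Theorem \ref{main}).

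For torsion-free groups we prove more. Outside one configuration involving rank two cusps, the boundary of the handlebody is homotopic to a Heegaard surface of the quotient manifold (see Theorem \ref{heegaard}). This gives a topological description of all generating pairs of all closed orientable hyperbolic $3$-manifold groups (see Corollary \ref{closed}). The first result extends to symmetric generating sets of any size and to closed surface groups (see Section \ref{general}).

The non-elementary discrete representations of a finitely generated group form a closed set \cite{JK}, and discreteness of a non-elementary group is decided by its two-generator subgroups \cite{Jorgensen}. The faithful part of this closed set is now well understood. Anderson and Canary \cite{AC1,AC2} proved most cases of J\o rgensen's conjecture that limits without new parabolics are strong, and the groups themselves are classified by the tameness and ending lamination theorems \cite{Agol,CG,BCM}.

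Much less is known about the unfaithful part, on which J\o rgensen's conjecture fails \cite{BS}. For two generators it has been studied in special families. Riley's conjecture was announced by Agol and proved by Akiyoshi, Ohshika, Parker, Sakuma and Yoshida \cite{AOPSY}, and the parabolic generating pairs were classified in \cite{ALSS}. See \cite{Gilman} for Fuchsian groups, \cite{KK} for groups with real parameters, and \cite{elliptic} for elliptic generators. Boileau and Weidmann \cite{BW} described the two-generator $3$-manifolds with non-trivial torus decomposition. The rank of a $3$-manifold group can be smaller than the Heegaard genus \cite{BZ,Li}, and Heusener and Weidmann \cite{HW} found closed hyperbolic $3$-manifolds with arbitrarily many Nielsen classes of generating pairs. Corollary \ref{closed} accounts for each such class.

The proof removes the self-intersections of a singular surface one at a time, while preserving a combinatorial form of surjectivity on fundamental groups. Several of its ingredients are classical. Surjectivity is expressed through the foldings of Stallings \cite{Stallings}; compare Po\'enaru \cite{Poenaru}. One of our two moves slides a branch point along a double curve, as in Osserman \cite{Osserman}. The other is the cut and paste operation of Dehn \cite{Dehn}, which at a single vertex is Kotzig's transformation of Euler tours \cite{Kotzig}. Related operations on singular surfaces appear in \cite{Dunwoody,Gabai,ORS}.

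\section{Preliminaries}

Here we fix notation and collect the facts needed in Section \ref{results}.

\subsection{Discrete representations}

Kleinian groups are discrete subgroups of $\PSL_2(\C)$, and they may have torsion. A representation is \emph{discrete} if its image is a Kleinian group; it need not be faithful. A \emph{half-turn} is an element of order two. Two elements of infinite order in an elementary Kleinian group commute, and a non-elementary Kleinian group fixes no point of the Riemann sphere.

We write $\cD(F)$ for the set of discrete faithful representations of a group $F$. Algebraic convergence means pointwise convergence. It is \emph{strong} if the images also converge, as closed subsets of $\PSL_2(\C)$, to the image of the limit. The fundamental group of an orbifold always means its orbifold fundamental group.

\subsection{Simple words and half-turns}\label{halfturns}

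Let $H$ be a handlebody of genus $g\ge2$, so that $F_g=\pi_1(H)$ is free of rank $g$. A \emph{simple word} is a non-trivial element of $F_g$ whose conjugacy class is represented by a simple closed curve on $\partial H$. Every automorphism of $F_g$ is induced by a homeomorphism of $H$, so this notion depends only on the group. The members of a basis are simple words, and so is the commutator of a basis of $F_2$.

Put $n=g+1$. The handlebody $H$ is the double cover of a ball branched over $n$ unknotted, unlinked arcs. The quotient orbifold has fundamental group
\[ W=\langle r_1,\dots,r_n\mid r_1^2,\dots,r_n^2\rangle , \]
and $F_g$ is the subgroup of words of even length, with basis $a_i=r_ir_n$ for $1\le i\le g$. The boundary $S_H$ of the quotient is a sphere with $2n$ cone points of order two. Inclusion induces an epimorphism $\varphi:\pi_1(S_H)\to W$, which takes a loop around a cone point to a conjugate of some $r_i$.

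Let $\rho$ be a discrete representation of $F_g$. Suppose that a half-turn $J$ conjugates each $\rho(a_i)$ to its inverse, and that $J\neq\rho(a_i)$ for all $i$. Then $\rho$ extends to a representation $\hat\rho$ of $W$, with
\[ \hat\rho(r_n)=J,\qquad \hat\rho(r_i)=\rho(a_i)J\quad(1\le i\le g). \]
Each $\hat\rho(r_i)$ is a half-turn. The group $\hat\rho(W)$ is Kleinian, as it contains $\rho(F_g)$ with index at most two.

J\o rgensen observed that such a $J$ exists whenever $g=2$ and $\rho(F_2)$ is non-elementary (see \cite[\S5.4]{Thurston}). If $A$ and $B$ are matrices representing the generators, then $J$ is represented by $AB-BA$.

\subsection{Paired discs}

Let $S$ be a closed, connected, orientable $2$-orbifold whose cone points, if there are any, have order two. Let $\theta$ be a homomorphism defined on $\pi_1(S)$. Curves in $S$ are required to miss the cone points, but discs may contain them.

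Let $\Delta\subset S$ be a disc with $k$ cone points and a basepoint on $\partial\Delta$. A \emph{standard system} for $\Delta$ is a sequence $y_1,\dots,y_k$ of simple loops in $\Delta$, disjoint except at the basepoint, each encircling one cone point, whose product is $\partial\Delta$. We call $\Delta$ \emph{paired} for $\theta$ if it has a standard system with
\[ \theta(y_{2j-1})=\theta(y_{2j})\qquad\text{whenever }2j\le k. \]
This does not depend on the basepoint, and it is automatic if $k\le1$.

A \emph{Hurwitz move} replaces two consecutive entries $(u,v)$ of a sequence by $(uvu^{-1},u)$ or by $(v,v^{-1}uv)$. On standard systems these moves are induced by homeomorphisms of $\Delta$ which fix $\partial\Delta$ pointwise. If $u^2=1$, then two Hurwitz moves take $(u,u,v)$ to $(v,u,u)$. Thus a block $(u,u)$ can be moved anywhere in a sequence without changing any entry.

\begin{lemma}\label{reverse}
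Let $\Delta$ be paired for $\theta$, and let $\tau$ be an orientation-reversing homeomorphism of $\partial\Delta$ which fixes a point $b$. Then $\tau$ extends to a homeomorphism $h$ of $\Delta$, permuting the cone points, such that $\theta\circ h_*=\theta$ on $\pi_1(\Delta,b)$.
\end{lemma}

\begin{proof}
Take a standard system at $b$ as in the definition. There is a reflection $R$ of $\Delta$ which fixes $b$ and takes $y_j$ to $y_{k+1-j}^{-1}=y_{k+1-j}$. The sequence $(\theta R_*(y_j))$ is the reverse of $(\theta(y_j))$. It consists of blocks $(u,u)$ and at most one further entry, so Hurwitz moves return it to $(\theta(y_j))$. Precompose $R$ with a homeomorphism inducing these moves. Finally, adjust the result in a collar by an isotopy fixing $b$, so that it restricts to $\tau$.
\end{proof}

The next lemma is proved by Artin's cancellation argument \cite{Artin}.

\begin{lemma}\label{artin}
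If $\Delta$ is a disc in $S_H$ and $\varphi(\partial\Delta)^2=1$, then $\Delta$ is paired for $\varphi$.
\end{lemma}

\begin{proof}
Every element of order two in $W$ is conjugate to some $r_i$. After a conjugation, the image of a standard system is therefore a sequence $(u_1,\dots,u_k)$ of conjugates of generators whose product has length at most one. We show by induction on $k$ that Hurwitz moves bring any such sequence to the required form.

Suppose that $k\ge2$. Apply Hurwitz moves to minimize the total length, and write each $u_j$ as a reduced word $wrw^{-1}$. In some product $u_ju_{j+1}$ the cancellation reaches the middle letter of the shorter factor, for otherwise all $k$ middle letters would survive in $u_1\cdots u_k$. If the two factors had different lengths, conjugating the longer by the shorter would shorten it. So they have the same length, and hence $u_j=u_{j+1}$. Move this block to the front and apply induction to the remaining entries.
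\end{proof}

\subsection{Handle decompositions and compression bodies}\label{handles}

Let $G$ be a finitely generated Kleinian group. By the tameness theorem \cite{Agol,CG}, in its form for orbifolds (see \cite{AOPSY}), $\Hyp^3/G$ is the interior of a compact orientable orbifold $O$. Triangulate $O$ so that the singular set is a subcomplex, and pass to the barycentric subdivision.

Removing an open regular neighborhood of the union of $\partial O$ and the $1$-skeleton leaves a handlebody $V$. The triangles not contained in $\partial O$ meet $V$ in discs, which we call \emph{walls}. The walls cut $V$ into balls, one in each tetrahedron. The meridians $c_i$ of the edges not contained in $\partial O$ are the cores of disjoint annuli $A_i\subset\partial V$. Let $n_i\ge1$ be the order of the edge corresponding to $c_i$.

One recovers $O$, up to a collar, by attaching a $2$-handle $(D^2/\Z_{n_i})\times[0,1]$ along each $A_i$ and then coning off the links of the interior vertices. We use the following properties.

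\begin{itemize}
\item[(H1)] $G$ is the quotient of $\pi_1(V)$ by the normal closure of the elements $c_i^{n_i}$. The order of $c_i$ in $G$ is $n_i$, and every element of finite order in $G$ is conjugate to a power of some $c_i$.
\item[(H2)] Each wall lies on two distinct balls and meets some $c_i$. Any two walls of a ball $B$ are connected by a sequence of walls of $B$ in which consecutive terms are joined by an arc of some $c_i\cap B$.
\end{itemize}

For (H2), note that every tetrahedron has an interior vertex, and that a triangle not contained in $\partial O$ has an edge not contained in $\partial O$.

We also need a standard consequence of the loop theorem and the product theorem \cite[Theorem 10.2]{Hempel}; see also \cite{Bonahon}.

\begin{lemma}\label{body}
Let $Z$ be a compact, connected, orientable, irreducible $3$-manifold, and let $P\subset\partial Z$ be a compact connected surface for which $\pi_1(P)\to\pi_1(Z)$ is onto. Then $Z$ is a compression body over $P$. That is, $Z$ is obtained from $P\times[0,1]$, where $P=P\times\{0\}$, by attaching $2$-handles along disjoint simple closed curves in $P\times\{1\}$ and filling spheres with balls.
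\end{lemma}

In this situation the attaching curves normally generate the kernel of $\pi_1(P)\to\pi_1(Z)$. Moreover, a simple closed curve in $\partial Z-P$ can be isotoped off the $2$-handles, so it is homotopic in $Z$ to a simple closed curve on $P$. A \emph{Heegaard surface} of a compact $3$-manifold is a closed surface which divides it into two compression bodies over that surface.

\section{The main results}\label{results}

We begin with the statement that simple words detect every failure of faithfulness.

\begin{theorem}\label{main}
Let $\rho:F_2\to\PSL_2(\C)$ be a discrete representation. Then either $\rho$ is faithful, or there is a simple word $w$ such that $\rho(w)$ has finite order.
\end{theorem}

Thus the discrete representations outside $\cD(F_2)$ lie on the hypersurfaces $\mathrm{tr}^2\rho(w)=4\cos^2(\pi q)$, with $w$ a simple word and $q$ rational. Primitive elements alone would not suffice, as the Fuchsian group of a torus with one cone point shows.

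In the absence of torsion we can identify the entire boundary of the handlebody. Let $\iota:\pi_1(\partial H)\to\pi_1(H)=F_2$ be induced by inclusion.

\begin{theorem}\label{heegaard}
Let $\rho:F_2\to\PSL_2(\C)$ be discrete, with torsion-free non-abelian image $\Gamma$, and let $M$ be the compact manifold with interior $\Hyp^3/\Gamma$. Then at least one of the following holds.
\begin{enumerate}
\item There is a homeomorphism from $\partial H$ onto a Heegaard surface of $M$ which induces $\rho\circ\iota$, up to conjugation in $\Gamma$.
\item Some simple closed curve divides $\partial H$ into two one-holed tori, and $\rho\circ\iota$ maps the fundamental group of each onto a rank two parabolic group.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{closed}
Let $M$ be a closed orientable hyperbolic $3$-manifold. Up to conjugation, the epimorphisms $F_2\to\pi_1(M)$ are exactly those induced by the homeomorphisms from $\partial H$ onto Heegaard surfaces of $M$ which take the meridians of $H$ to null-homotopic curves in $M$. The kernel of each is normally generated by at most four simple words.
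\end{corollary}

\begin{proof}
The second case of Theorem \ref{heegaard} cannot occur. Conversely, a homeomorphism as described induces an epimorphism $\pi_1(\partial H)\to\pi_1(M)$ which factors through $\iota$. Its kernel is normally generated by two meridians from each side of the Heegaard surface.
\end{proof}

Theorem \ref{main} also shows that the hypotheses under which limits are strong need only be tested on simple words.

\begin{corollary}\label{limits}
Let $\rho$ be an algebraic limit of non-elementary discrete representations $\rho_j$ of $F_2$, and suppose that $\rho(w)$ is loxodromic for every simple word $w$. Then $\rho\in\cD(F_2)$, and $\rho(F_2)$ has no parabolic elements. If the $\rho_j$ are faithful, they converge strongly to $\rho$.
\end{corollary}

\begin{proof}
The representation $\rho$ is discrete by \cite{JK}, and so it is faithful by Theorem \ref{main}. A relative compact core \cite{McCullough} of its quotient is a handlebody of genus two, and each maximal parabolic subgroup is generated by a simple closed curve on the boundary of this core. Hence there are no parabolic elements. Strong convergence follows from \cite{AC1} if the domain of discontinuity is non-empty, and from tameness and \cite{Canary} if it is empty.
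\end{proof}

We deduce both theorems from the following embedding theorem.

\begin{theorem}\label{embed}
Let $S$ be a closed, connected, orientable $2$-orbifold all of whose cone points have order two. Let $\theta$ be an epimorphism from $\pi_1(S)$ to a Kleinian group $G$ which takes the loop around each cone point to a half-turn. Suppose that
\begin{itemize}
\item[{\rm (P)}] every simple closed curve in $S$ whose image under $\theta$ has finite order bounds a disc which is paired for $\theta$.
\end{itemize}
Then the following hold, where $O$ is the compact orbifold with interior $\Hyp^3/G$.
\begin{enumerate}
\item The kernel of $\theta$ is normally generated by powers of simple closed curves.
\item Up to conjugation, $\theta$ is induced by an embedding of $S$ as a suborbifold of $O$. It divides $O$ into two pieces $O_+$ and $O_-$, and both maps $\pi_1(S)\to\pi_1(O_\pm)$ are onto.
\end{enumerate}
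\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that every simple word has image of infinite order. Then $\rho(a_1)$ and $\rho(a_2)$ have infinite order and do not commute, so $\rho(F_2)$ is non-elementary. Let $\hat\rho$ be the extension of Section \ref{halfturns}, and put $\theta=\hat\rho\circ\varphi$.

Let $s$ be a simple closed curve in $S_H$ with $\theta(s)$ of finite order. A component of the preimage of $s$ in $\partial H$ is a simple closed curve representing $s$ or $s^2$. By our assumption it is trivial in $F_2$, so $\varphi(s)^2=1$. By Lemma \ref{artin}, the discs bounded by $s$ are paired for $\varphi$, and therefore for $\theta$. Thus (P) holds.

For such an $s$, the element $\varphi(s)$ is trivial or conjugate to some $r_i$, so it has the same order as $\theta(s)$. Theorem \ref{embed}(1) now gives $\ker\theta\subset\ker\varphi$. As $\varphi$ is onto, $\hat\rho$ is faithful, and so is $\rho$.
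\end{proof}

\begin{proof}[Proof of Theorem \ref{heegaard}]
Define $\theta=\hat\rho\circ\varphi$ as before. Since $\Gamma$ contains no half-turn, it has index two in $G=\hat\rho(W)$, and $\theta^{-1}(\Gamma)=\pi_1(\partial H)$. We assume that the second conclusion fails, and verify (P). Let $s$ be a simple closed curve in $S_H$ with $\theta(s)$ of finite order. It bounds a disc with at most three cone points, and there is nothing to prove if it has at most one.

If the disc has two cone points, then $\theta(s)=\theta(y_1y_2)$ lies in $\Gamma$. It is therefore trivial, and the disc is paired.

If there are three cone points on each side of $s$, then $\theta(s^2)=1$. The two sides lift to one-holed tori whose fundamental groups have abelian images in $\Gamma$. By assumption one of them, $T$, has trivial or infinite cyclic image. So $\theta$ factors through $H_1(T)$ on this side, and kills a primitive class. The loops $y_1y_2$ and $y_2y_3$ give a basis of $H_1(T)$. Hurwitz moves lift to the Dehn twists about these curves, which generate $\mathrm{SL}_2(\Z)$. We may thus choose the standard system so that $\theta(y_1y_2)=1$, and the disc is paired.

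Theorem \ref{embed}(2) embeds $S_H$ in $O$. This embedding lifts to an embedding of $\partial H$ in the double cover $M$ of $O$. The lift induces $\rho\circ\iota$, and its image carries the fundamental group of each of its two sides. These sides are irreducible, because $M$ is irreducible and the surface does not lie in a ball. By Lemma \ref{body} it is a Heegaard surface.
\end{proof}

The rest of this section is the proof of Theorem \ref{embed}, which has three steps. In Step 1 we represent $\theta$ by a singular surface in the handlebody $V$ of Section \ref{handles}, and encode this surface by curves drawn on spheres. In Step 2 we remove all the crossings of these curves. In Step 3 we show that the resulting embedded surface divides $V$ into two compression bodies.

\medskip\noindent
{\bf Step 1:} A map $f:P\to V$ of a compact connected surface is a \emph{$\theta$-surface} if it has the following two properties.
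\begin{itemize}
\item[(S1)] Each component of $\partial P$ is mapped into the interior of some $A_i$, and distinct components have disjoint images.
\item[(S2)] $P$ can be embedded in $S$, missing the cone points, so that its complement is a union of open discs with at most one cone point each, and so that the composition $\pi_1(P)\to\pi_1(V)\to G$ agrees with $\theta$ up to conjugation.
\end{itemize}

A \emph{pattern} consists of finitely many closed curves on $\partial V$ and finitely many proper arcs in each wall, such that the endpoints of the arcs are exactly the points where the closed curves meet the walls. We require the curves and arcs to be in general position, each closed curve to meet a wall, and each wall to contain an arc. The double points of the pattern are its \emph{nodes}. A node is \emph{interior} if it lies in a wall, and is otherwise a \emph{boundary} node.

From now on, a \emph{sphere} means the boundary of one of the balls into which the walls cut $V$. The part of a pattern on a sphere is a graph whose vertices of valence four are the nodes. An interior node lies on two distinct spheres, and a boundary node on one.

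A \emph{state} $X$ chooses at each node one of the three ways of dividing the four half-edges into two pairs. The pairs are the \emph{strands} at the node. The node is a \emph{crossing} if opposite half-edges are paired, and is otherwise \emph{smoothed}. At an interior node the same choice is used on both spheres. A state decomposes the graph on each sphere into closed curves, its \emph{circuits}. A node is a \emph{fold} on a sphere if its two strands belong to the same circuit of that sphere.

Regard each ball as the cone on its boundary. The cone on a circuit is then an abstract disc mapped into the ball, with one \emph{apex} over the center. Gluing these discs along the edges which lie in walls produces a compact surface $P(X)$ and a map $f_X:P(X)\to V$.

A \emph{partition} for $X$ is an equivalence relation on the circuits under which equivalent circuits lie on the same sphere. It is \emph{closed} if, at each interior node, the two strands lie on equivalent circuits of one of the two spheres if and only if they do so on the other. We call $X$ \emph{admissible} if
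\begin{itemize}
\item[(A1)] $f_X$ is a $\theta$-surface, and
\item[(A2)] every closed partition for $X$ has a single class on each sphere.
\end{itemize}

\begin{proposition}\label{start}
Some pattern has an admissible state.
\end{proposition}

\begin{proof}
We first construct a $\theta$-surface for which $\pi_1(P)\to\pi_1(V)$ is onto. Take standard generators $\alpha_j,\beta_j,x_j$ of $\pi_1(S)$, where the $x_j$ encircle the cone points. Lift their images to $\pi_1(V)$, using (H1) to lift each $\theta(x_j)$ to a conjugate of a power of some $c_i$. The word $\prod[\alpha_j,\beta_j]\prod x_j$ in these lifts lies in the kernel of $\pi_1(V)\to G$. It therefore becomes trivial when multiplied by a suitable product $z_1\cdots z_m$ of conjugates of the elements $c_i^{\pm n_i}$.

We are free to lengthen the list $z_1,\dots,z_m$ by pairs $z,z^{-1}$ of such conjugates. Since $\theta$ is onto and $\pi_1(V)$ is finitely generated, we can arrange that the lifts and the $z_j$ generate $\pi_1(V)$, and that every index $i$ occurs. Remove from $S$ a disc around each cone point and one further disc for each $z_j$. The chosen elements define a map $f$ of the remaining surface $P$ into $V$. Placing the boundary curves in disjoint thin subannuli of the $A_i$, we obtain the desired $\theta$-surface. Each boundary curve meets a wall, and each wall meets a boundary curve.

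Next make $f$ transverse to the walls, and cut $P$ along their preimages. We claim that, after removing further discs from $P$, we can make all the pieces discs. Let $Q$ be a piece which is not a disc, mapped into the ball $B$. Choose a non-separating proper arc $a$ in $Q$ whose endpoints are mapped to walls $D$ and $D'$. By (H2) there are walls $D=D_0,\dots,D_l=D'$ of $B$, with $l\ge1$, such that consecutive ones are joined by arcs of the $c_i$.

Choose $l-1$ points in order along $a$, and push a small disc around the $j$-th point through $D_j$. These discs become new pieces, and they divide $a$ into $l$ arcs. The walls and balls are contractible. So, without changing the pieces, we can homotope $f$ to take each of these arcs to an arc in some $A_i\cap B$ which joins the appropriate walls and misses all the boundary curves and all the other such arcs. Remove from $P$ a thin open disc around each of the $l$ arcs, and map its boundary to a thin inessential simple closed curve in $A_i$ around the image arc.

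The result is a $\theta$-surface which is still onto on fundamental groups. The piece $Q$ has been cut along $a$, the new pieces are discs, and the other pieces have not changed topologically. Repetition proves the claim.

The preimages of the walls are now arcs, since a closed curve would bound a disc on each side. Homotope $f$ so that their images and the boundary curves are in general position, and so that \emph{any two arcs in the same wall cross each other}. This defines a pattern. Let $X$ be the state in which every node is a crossing. After a homotopy on each piece we have $f=f_X$, so (A1) holds.

To prove (A2), let $\Theta$ be the graph dual to the walls, and let $Y$ be the graph with a vertex for each circuit and an edge for each arc. The natural map $Y\to\Theta$ is onto on fundamental groups. Suppose that a closed partition is given. Any two arcs in a wall share a node. Hence, if they lie on equivalent circuits on one side of the wall, they do so on the other.

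Identify all such pairs of edges of $Y$, together with all equivalent vertices. The quotient is a connected graph whose map to $\Theta$ is locally injective and onto on fundamental groups. Such a map is injective, because attaching trees extends it to a covering of degree one (see \cite{Stallings}). So the partition has one class on each sphere.
\end{proof}

\medskip\noindent
{\bf Step 2:} We keep this pattern fixed and vary only the state. The next lemma contains the only use of hypothesis (P).

\begin{lemma}\label{switch}
Let $X$ be an admissible state, and let the node $p$ be a fold on the sphere $\partial B$. Then some admissible state $X'$ differs from $X$ at $p$ and nowhere else. If $p$ is interior and is not a fold on its other sphere, then $X'$ can be chosen to split the circuit of $\partial B$ through $p$ into two circuits.
\end{lemma}

\begin{proof}
The circuit through $p$ on $\partial B$ consists of two loops based at $p$. Call the pairing which joins the two ends of each loop the \emph{splitting pairing}. It is not the pairing chosen by $X$.

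Write $P=P(X)$, and let $b\in P$ be the apex of this circuit. Let $\ell\subset V$ be the radial arc from the center of $B$ to $p$, continued to the center of the second ball if $p$ is interior. The two strands give two copies of $\ell$ in $P$, both starting at $b$. Changing the state at $p$ amounts to cutting $P$ along these copies and gluing the four resulting sides in different pairs.

Suppose first that $p$ is interior and is not a fold on its other sphere. The two copies of $\ell$ end at different apexes, so they form an embedded arc with midpoint $b$ in the interior of $P$. Cutting along it opens a hole with four sides. The splitting pairing closes the hole again, by gluing together the two sides which meet at each of the two copies of $b$. Let $X'$ use this pairing.

A small disc around the arc has been replaced by another disc with the same boundary, and both are mapped into a contractible neighborhood of $\ell$. Thus $P(X')$ is homeomorphic to $P$, and $f_{X'}$ is homotopic to $f_X$ relative to the boundary. This proves (A1). The two circuits through $p$ on the other sphere have been joined, so $p$ is a fold of $X'$ on that sphere.

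In the remaining cases, let $X'$ use the pairing which is neither that of $X$ nor the splitting pairing. Regard $P$ as a subset of $S$, as in (S2). If $p$ is interior and is a fold on both spheres, the two copies of $\ell$ form a simple closed curve $s$, and $\theta(s)=1$.

If $p$ is a boundary node, they form a proper arc. By (S1), its endpoints lie on the same component of $\partial P$. Complete it to a simple closed curve $s$ by an arc in the complementary disc which runs alongside that component. Since the component is mapped into some $A_i$, the element $\theta(s)$ is conjugate to a power of $c_i$.

In both cases $\theta(s)$ has finite order, so $s$ bounds a paired disc $\Delta$. Let $P_1=P\cap\Delta$, and let $P_2$ be the closure of $P-P_1$. Near $b$, these are the cones on the two loops of the circuit, so the splitting pairing would glue each $P_j$ to itself. The pairing of $X'$ glues $P_1$ to $P_2$ by the reflection of $s\cap P$ which exchanges the two copies of $\ell$.

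Extend this reflection to $s$, and then to a homeomorphism $h$ of $\Delta$ as in Lemma \ref{reverse}. Using $h$ on $P_1$ and the inclusion on $P_2$, we embed $P(X')$ in $S$. The complement again consists of discs with at most one cone point each. The group $\pi_1(P(X'),b)$ is generated by $\pi_1(P_1,b)$ and $\pi_1(P_2,b)$, and the maps of $P_1$ and $P_2$ to $V$ are unchanged. Since $\theta\circ h_*=\theta$, property (S2) holds for $X'$. The boundary components have the same images as before, so (S1) holds as well. The node $p$ remains a fold.

It remains to check (A2). View a partition as a partition of the edges of the graph on each sphere. In both $X$ and $X'$, the node $p$ is a fold on at least one sphere. So a closed partition for either state puts the four edges at $p$ into a single class, on each sphere containing $p$. As the states agree elsewhere, they have the same closed partitions.
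\end{proof}

Now choose an admissible state $X$ with the least possible number of crossings. By Lemma \ref{switch},
\begin{itemize}
\item[$(*)$] in an admissible state with this number of crossings, no crossing is a fold.
\end{itemize}
Pull the two strands slightly apart at each smoothed node. By $(*)$, the circuits of $X$ become Jordan curves, and two of them meet only at crossings. At each smoothed node draw a short arc from one strand to the other, the \emph{bridge} of the node. Bridges are mutually disjoint, and their interiors miss all circuits. Surgery along a thin band around a bridge changes the smoothing at that node to the other smoothing.

Orient $V$ and the surface $P(X)$. This gives each circuit a positive and a negative side in its sphere, and an edge in a wall receives the same positive side from both spheres. Call a smoothed interior node \emph{positive} if its bridge leaves both strands on their positive sides, and \emph{negative} if it leaves both on their negative sides. At this stage a node might be neither.

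We construct the \emph{positive partition} as follows. Start with each circuit in a class of its own. Look for a positive node whose strands lie in the same class on one sphere and in different classes on the other. Merge these two classes, and call the bridge of the node, regarded as an arc on the second sphere, a \emph{positive link}. Repeat until there is no such node. Two circuits then lie in the same class exactly when they are joined by a chain of positive links. The \emph{negative partition} and the \emph{negative links} are constructed in the same way, starting afresh and using negative nodes.

\begin{lemma}\label{onesign}
Distinct circuits in the same class of the positive partition are disjoint. The same holds for the negative partition.
\end{lemma}

\begin{proof}
By symmetry we consider the positive partition. Suppose that the $k$-th merge is the first to produce a class containing two circuits which cross. Let $p_1,\dots,p_k$ be the nodes used up to that point, and let $X_j$ be obtained from $X$ by changing the smoothing at $p_1,\dots,p_j$. Each $X_j$ has the same crossings as $X$. We show that $X_k$ is admissible and violates $(*)$.

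Let $j<k$, and let $\cA$ be a class present after $j$ merges. Its circuits are disjoint Jordan curves, connected to one another by links which leave on positive sides. Each of them therefore lies on the positive side of every other. It follows that the closed discs which they bound on their negative sides are pairwise disjoint.

On either of its spheres, the bridge of any of $p_1,\dots,p_j$ has both ends in one class. Let $N_j(\cA)$ be the union of the negative discs of $\cA$ with thin bands around those of these bridges which end on $\cA$. This is a connected subsurface of the sphere, and its boundary curves are the circuits of $X_j$ which come from $\cA$. Since $N_j(\cA)$ is connected, each of its complementary regions is a disc bounded by a single circuit of $X_j$.

On one of its spheres, the bridge of $p_{j+1}$ has both ends on a single class $\cA$. It leaves on the positive sides, so it lies in a complementary region of $N_j(\cA)$. Hence $p_{j+1}$ is a fold of $X_j$ on this sphere, and surgery along the bridge splits the circuit in two. On the other sphere the strands lie in different classes, and so on different circuits of $X_j$. By the last assertion of Lemma \ref{switch}, $X_{j+1}$ is admissible if $X_j$ is. Thus $X_k$ is admissible.

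Let $\cA$ and $\cA'$ be the classes joined by the $k$-th merge, and let $\beta$ be the link which joins them. Form a closed disc $E$ from $N_{k-1}(\cA)$ by filling in every complementary region except the one containing the interior of $\beta$. Form $E'$ from $N_{k-1}(\cA')$ in the same way. The arc $\beta$ joins $\partial E$ to $\partial E'$, and its interior lies outside both discs.

If $\partial E$ and $\partial E'$ were disjoint, each would therefore lie outside the other disc, and $E$ would be disjoint from $E'$. This is impossible, since a circuit of $\cA$ crosses a circuit of $\cA'$. So the circuits $\partial E$ and $\partial E'$ of $X_{k-1}$ meet at a crossing. In $X_k$, surgery along $\beta$ has joined them into one circuit, and this crossing is a fold. This contradicts $(*)$.
\end{proof}

Call two circuits \emph{related} if they are equal or are joined by a chain of links, of either sign.

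\begin{lemma}\label{twosigns}
\begin{enumerate}
\item Distinct related circuits are disjoint.
\item Suppose that an arc $\beta$ on a sphere has its ends on related circuits, and that its interior misses all circuits. Then $\beta$ leaves on sides of the same sign at its two ends, and the circuits at its ends lie in one class of the partition of that sign.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (1) fails. Take a shortest chain of circuits $C_0,\dots,C_m$, with consecutive ones joined by links, such that $C_0$ crosses $C_m$. The circuits in the chain are distinct, and no other two of them cross. Fix $j$ with $0<j<m$. The union of the circuits and links of the chain, with $C_j$ removed, is connected, because $C_0$ meets $C_m$. It therefore lies on one side of the Jordan curve $C_j$. So the two links at $C_j$ have the same sign. All the links of the chain then have the same sign, contrary to Lemma \ref{onesign}.

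If the ends of $\beta$ lie on one circuit, (2) follows from the Jordan curve theorem. Otherwise take a chain of distinct circuits $C_0,\dots,C_m$ joining the ends of $\beta$. These circuits are disjoint, by (1). For each $j$ with $0\le j\le m$, the union of $\beta$ with the circuits and links of the chain remains connected when $C_j$ is removed. So the two arcs attached to $C_j$ leave it on the same side. It follows that all the links have one sign, and that $\beta$ leaves on the side of that sign at both ends.
\end{proof}

\begin{proposition}\label{nocross}
Any two circuits on the same sphere are related, and $X$ has no crossings.
\end{proposition}

\begin{proof}
We show that the partition into classes of related circuits is closed. Suppose that the strands at an interior node $p$ lie on related circuits of one sphere. By $(*)$ and Lemma \ref{twosigns}(1), $p$ is not a crossing. Apply Lemma \ref{twosigns}(2) to its bridge. We find that $p$ is positive or negative, and that on this sphere its strands lie in one class of the partition of the same sign. The construction of that partition has terminated, so the strands lie in one class on the other sphere too. In particular they lie on related circuits there.

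The first assertion now follows from (A2). The second follows from the first, together with $(*)$ and Lemma \ref{twosigns}(1).
\end{proof}

\medskip\noindent
{\bf Step 3:} The circuits on each sphere are now disjoint Jordan curves. Replacing their cones by disjoint discs, we homotope $f_X$ to a proper embedding which is still a $\theta$-surface. We identify $P=P(X)$ with its image. It meets each wall in a non-empty family of arcs; there are no closed curves, since $P$ is connected and has boundary.

Consider a component $R$ of the complement of the circuits in a sphere. By Proposition \ref{nocross} and Lemma \ref{twosigns}(2), either $R$ lies on the positive side of all its boundary circuits, or it lies on the negative side of them all. Moreover, these circuits lie in one class of the partition of that sign. They form the entire class, since two circuits joined by a link adjoin the same region on the side of the link.

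It follows that $P$ divides $V$ into a positive part $V_+$ and a negative part $V_-$. Each is a union of balls glued along discs. The part $V_+$ has a spine $\Theta_+$ with a vertex for each class of the positive partition, and an edge for each component of the intersection of $V_+$ with a wall.

We claim that $\pi_1(P)\to\pi_1(V_+)$ is onto. Let $Y$ be the graph with a vertex for each circuit and an edge for each arc in which $P$ meets a wall. The inclusion of $P$ in $V_+$ corresponds to a map $Y\to\Theta_+$ which is onto on edges.

The two arcs through a positive node have the same image in $\Theta_+$. So each merge in the construction of the positive partition can be realized by identifying two edges which have a common endpoint and the same image in $\Theta_+$. Such an identification is onto on fundamental groups. The graph obtained after all the merges maps to $\Theta_+$ bijectively on vertices and surjectively on edges, so this last map is also onto on fundamental groups. This proves the claim. The same argument applies to $V_-$.

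By Lemma \ref{body}, the handlebodies $V_+$ and $V_-$ are compression bodies over $P$. By van Kampen's theorem, $\pi_1(P)\to\pi_1(V)$ is onto, and its kernel is normally generated by simple closed curves on $P$.

A boundary curve of $A_i$ misses $P$, so it lies in $\partial V_+-P$ or in $\partial V_--P$. Hence $c_i$ is homotopic in $V$ to a simple closed curve on $P$. By (H1), the kernel of $\pi_1(P)\to G$ is normally generated by powers of simple closed curves on $P$. Since $\pi_1(P)$ maps onto $\pi_1(S)$, property (S2) gives conclusion (1) of Theorem \ref{embed}.

Finally, each component of $\partial P$ is a simple closed curve in some $A_i$. It is either inessential in $A_i$, and then trivial in $G$, or parallel to $c_i$, and then of order $n_i$ in $G$. By (S2), the components which surround cone points of $S$ are parallel to curves $c_i$ with $n_i=2$. Every other component is inessential in its annulus or is parallel to a curve $c_i$ with $n_i=1$.

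Cap off $\partial P$ by disjoint discs in the $2$-handles, each meeting the cocore once if its boundary is essential in $A_i$ and not at all otherwise. The result is an embedded copy of the orbifold $S$ whose inclusion induces $\theta$. It divides $O$ into pieces $O_\pm$. Each $O_\pm$ is obtained from $V_\pm$ by successively attaching finite quotients of balls along connected sets which carry their fundamental groups. So $\pi_1(V_\pm)\to\pi_1(O_\pm)$ is onto, and conclusion (2) follows. This completes the proof of Theorem \ref{embed}.\hfill$\square$

\section{Generalizations}\label{general}

The number of generators entered the proof of Theorem \ref{main} only through the existence of the half-turn $J$. Assuming this symmetry gives a statement in every rank.

\begin{theorem}\label{higher}
Let $\rho:F_g\to\PSL_2(\C)$ be discrete, and suppose that a single half-turn conjugates the image of each member of a basis to its inverse. Then either $\rho$ is faithful, or some simple word has image of finite order.
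\end{theorem}

\begin{proof}
Suppose that every simple word has image of infinite order. Then no member of the basis is mapped to the half-turn, so $\rho$ extends to $W$ as in Section \ref{halfturns}. Lemma \ref{artin} and Theorem \ref{embed} allow any number of cone points, so the rest of the proof of Theorem \ref{main} applies unchanged.
\end{proof}

Theorem \ref{embed} also applies to surfaces without cone points. For maps between surfaces the following statement is due to Gabai \cite{Gabai}, and discrete representations into $\PSL_2(\R)$ are treated in \cite{real}.

\begin{theorem}\label{surface}
Let $S$ be a closed orientable surface, and let $\rho:\pi_1(S)\to\PSL_2(\C)$ be discrete. Then either $\rho$ is faithful, or some essential simple closed curve on $S$ has image of finite order.
\end{theorem}

\begin{proof}
If there is no such curve, then every simple closed curve with image of finite order bounds a disc, so (P) holds. By Theorem \ref{embed}(1), the kernel is normally generated by powers of these inessential curves, and is therefore trivial.
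\end{proof}

The proof of Theorem \ref{embed} uses hyperbolic geometry only to supply the handle decomposition. Applied to a sphere and a closed simply connected $3$-manifold, the same three steps produce a Heegaard surface of genus zero, and so recover Perelman's theorem that the manifold is the $3$-sphere. We make no use of this, but it shows how much rests on Step 2.

Two natural questions remain open. We do not know whether Theorem \ref{higher} holds without the half-turn when $g\ge3$. Also, discreteness is what makes our patterns finite, so the method does not show that conditions on simple curves \emph{imply} discreteness. Bowditch \cite{Bowditch} conjectured such an implication for the once-punctured torus, where a computer-assisted proof has recently been given \cite{torus}. We do not settle the corresponding question for closed surfaces.

\end{document}
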